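\documentclass[11pt]{amsart}
\usepackage{amsthm, amsmath, amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{Remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\calB}{\mathcal B}
\newcommand{\calA}{\mathcal A}
\newcommand{\calY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}

\title[Compact quotients with regular isotropy group]{Compact quotients of nonarchimedean \\ homogeneous spaces with regular isotropy group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{Primary 22E40, 20G25; Secondary 20E42, 57S30}

\begin{abstract}
Let $G$ be an almost simple group over a nonarchimedean local field $F$. Let $H$ be a proper connected reductive subgroup which is normalized by a maximal split torus of $G$. We prove that $G(F)/H(F)$ has no compact Clifford--Klein form unless $H(F)$ is compact. There is no restriction on the type of $G$, on the corank of $H$, or on the characteristic of $F$. We replace discrete groups by certain subsets of $G(F)$ whose existence is inherited by intermediate subgroups. This reduces the main case to corank one, where we find an obstruction using the Cartan projection and Busemann functions on the Bruhat--Tits building. The method also applies to many subgroups which are not normalized by a maximal split torus.
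\end{abstract}

\maketitle

\section{Introduction}

A basic problem about discrete subgroups of reductive groups is to decide which homogeneous spaces have compact quotients. Let $G$ be a connected reductive group over a local field $F$, and let $H$ be a connected reductive subgroup. We say that $G(F)/H(F)$ has a {\em compact quotient}, or a compact Clifford--Klein form, if some discrete subgroup $\Gamma \subset G(F)$ acts on it properly discontinuously and cocompactly. If $H(F)$ is compact, this just asks for a uniform lattice. The problem for noncompact $H(F)$ was first studied in general by Kobayashi \cite{Ko89}.

We first recall the situation for $F = \mathbb R$. A compact quotient is called {\em standard} if $\Gamma$ is a uniform lattice in a reductive subgroup which acts properly and cocompactly. Kobayashi conjectured that a space with a compact quotient also has a standard one (see \cite{KMT}, Conj.~1.2). Much of the work on this conjecture concerns subgroups $H$ which are {\em regular} in $G$, by which we mean that $H$ is normalized by a maximal $F$-split torus of $G$. Derived groups of Levi subgroups are typical examples. The single family ${\rm SL}_n(\mathbb R)/{\rm SL}_m(\mathbb R)$, $n > m \geq 2$, was studied in \cite{LZ}, \cite{Be}, \cite{Sh} and elsewhere. It was shown to have no compact quotients only recently, together with many other families, by Kassel--Tholozan \cite{KT} and Kassel--Morita--Tholozan \cite{KMT}. Their proofs use the fact that a compact quotient is a closed manifold or orbifold, through cohomological dimension in \cite{KT} and through the homotopy theory of sphere bundles in \cite{KMT}.

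Now let $F$ be nonarchimedean. A compact quotient is then totally disconnected, these tools are not available, and much less is known. If $G$ and $H$ have the same $F$-rank, only finite groups act properly; this is the Calabi--Markus phenomenon (\cite{CM}, \cite{Ko89}). In characteristic zero, Benoist \cite{Be} found an obstruction coming from the opposition involution. It applies for instance to ${\rm SL}_n/{\rm SL}_{n-1}$ with $n$ odd, and Kassel \cite{Ka} refined it in corank one. However, it adds nothing to the rank condition when the relative Weyl group contains $-1$, as it does for split groups of type $B_n$, $C_n$, $G_2$, $F_4$, $E_7$ and $E_8$. The representation-theoretic methods of Margulis \cite{Ma97} and Shalom \cite{Sh} are not tied to $\mathbb R$, but they require $H$ to be small in $G$.

We settle the problem for all regular subgroups of almost simple groups. From now on $F$ is a nonarchimedean local field of any characteristic.

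\begin{theorem} \label{main_thm}
Let $G$ be an almost $F$-simple group, and let $H \neq G$ be a connected reductive subgroup which is regular in $G$. If $H(F)$ is not compact, then $G(F)/H(F)$ has no compact quotient.
\end{theorem}

In characteristic zero $G(F)$ has uniform lattices \cite{BH}, so we obtain a classification.

\begin{cor}
Suppose ${\rm char}(F) = 0$. Let $G$ be almost $F$-simple and let $H$ be a regular connected reductive subgroup. Then $G(F)/H(F)$ has a compact quotient if and only if $H$ is anisotropic or $H = G$. In particular, the analogue over $F$ of Kobayashi's conjecture holds for these spaces.
\end{cor}

It would be convenient to shrink $G$ to a small subgroup $G'$ containing $H$. A group $\Gamma$ as above need not meet $G'(F)$ in anything useful, so we give up the group structure.

\begin{defn} \label{cc_defn}
A subset $Y \subset G(F)$ is a {\em coarse complement} to $H(F)$ if
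\begin{enumerate}
\item[(i)] $G(F) = Y \, C \, H(F)$ for some compact set $C \subset G(F)$;
\item[(ii)] $Y^{-1}Y \cap D\,H(F)\,D$ is relatively compact for every compact set $D \subset G(F)$.
\end{enumerate}
\end{defn}

Condition (ii) is the notion of properness for subsets used by Benoist \cite{Be} and Kobayashi \cite{Ko96}, applied to $Y^{-1}Y$. A discrete group which gives a compact quotient is a coarse complement. Unlike compact quotients, coarse complements are easily seen to pass from $G$ to $G'$ (Lemma \ref{heredity}). This leads to the next result, in which $G$ is arbitrary and $H$ need not be regular in $G$.

\begin{theorem} \label{overgroup_thm}
Let $H \subset G' \subset G$ be connected reductive groups over $F$. Suppose that $H$ is regular in $G'$, and that some isotropic simple factor of $H$ is not normal in $G'$. Then $H(F)$ has no coarse complement in $G(F)$. In particular, $G(F)/H(F)$ has no compact quotient.
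\end{theorem}

The heart of the matter is the following statement in corank one. Let $A$ be a maximal $F$-split torus of $G$, with relative Weyl group $W$, and fix a $W$-invariant inner product on $X_*(A)_{\mathbb R}$.

\begin{theorem} \label{corank1_thm}
Let $\chi \in X_*(A)$ be nonzero. Let $H \subset G$ be a connected reductive subgroup which commutes with the image of $\chi$, and which has a maximal $F$-split torus $A_H \subset A$ with $X_*(A_H)_{\mathbb R} = \chi^\perp$. If the orbit $W\chi$ has at least three elements, then $H(F)$ has no coarse complement in $G(F)$.
\end{theorem}

We deduce Theorem \ref{overgroup_thm} from this in section \ref{intermediate_sec}. The only case of Theorem \ref{main_thm} which then remains is the one where $H_{\rm der}$ is anisotropic. That case is within reach of Margulis' method \cite{Ma97}, and we include his argument in section \ref{toral_sec} in a form valid in every characteristic. In section \ref{examples_sec} we give examples, among them Stiefel varieties and other spaces with non-regular isotropy group, and we show that regularity cannot simply be dropped from Theorem \ref{main_thm}. We do not solve the existence problem for arbitrary $H$.

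The proof of Theorem \ref{corank1_thm} owes two ideas to earlier work. The descent in Lemma \ref{connected} is adapted from the proof of the sharpness theorem of Kassel and Tholozan \cite{KT}. Lemma \ref{bottleneck} builds on Kassel's observation \cite{Ka} that, in corank one, Cartan projections which move in bounded steps and stay far from the Cartan projection of $H(F)$ cannot cross it.

\section{Notation} \label{notation_sec}

\subsection{Groups and root systems}

Let $\varpi$ be a uniformizer of $F$. All algebraic groups and subgroups are defined over $F$. The {\em simple factors} of a connected reductive group $G$ are the almost $F$-simple normal subgroups of $G_{\rm der}$.

Let $A$ be a maximal $F$-split torus of $G$, with normalizer $N$ and relative Weyl group $W$. Put $\fa = X_*(A)_{\mathbb R}$ and fix a $W$-invariant inner product $\langle \cdot, \cdot \rangle$ on $\fa$. We use it to view the relative root system $\Phi$ as a subset of $\fa$. The irreducible components of $\Phi$ correspond to the isotropic simple factors of $G$. Each such factor is generated by its root groups, and these are affine spaces as $F$-varieties \cite{BoT65}.

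By the Cartan decomposition (\cite{BT}, 4.4.3; see also \cite{HR}, Thm.~1.0.3) and the cocompactness of $A(F)$ in its centralizer, there is a compact set $D$ such that
\begin{equation} \label{Cartan}
G(F) = D \, A(F) \, D.
\end{equation}

\subsection{The building} \label{building_subsec}

We use the following standard facts from \cite{BT} and \cite{Tits}, \S 2. The extended building $\calB$ of $G(F)$ is a proper ${\rm CAT}(0)$ space, with metric $d$. The group $G(F)$ acts properly on it by isometries, with open stabilizers.

Let $\calA$ be the apartment of $A$. We fix an origin $o \in \calA$ and so identify $\calA$ with $\fa$. The group $N(F)$ acts on $\calA$ by affine isometries whose linear parts make up $W$. The group $A(F)$ acts by translations, and $\lambda(\varpi)$ translates by $\pm \lambda$ for $\lambda \in X_*(A)$. The apartments are the sets $g\calA$ with $g \in G(F)$, and any two closed facets lie in a common apartment.

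Given $x, x' \in \calB$, choose $g \in G(F)$ with $gx, gx' \in \calA$. The class
$$
\mu(x,x') := gx' - gx \in \fa/W
$$
does not depend on $g$. This is the geometric form of the Cartan projection.

\subsection{Points at infinity} \label{infinity_subsec}

For $\xi$ in the visual boundary of $\calB$, let $b_\xi$ be its Busemann function, normalized by $b_\xi(o) = 0$. It is $1$-Lipschitz. We identify unit vectors $e \in \fa$ with points at infinity of $\calA$, so that $b_e(x) = -\langle e, x\rangle$ for $x \in \calA$.

Every geodesic ray lies in an apartment. The $G(F)$-orbit of $e$ meets the boundary of $\calA$ exactly in $We$. If $e$ is proportional to a cocharacter, the stabilizers of $\pm e$ are $P^\pm(F)$ for two opposite parabolic subgroups $P^\pm$, and the big cell $P^+(F)P^-(F)$ is dense in $G(F)$.

\section{Corank one: reduction to a lemma on horoballs} \label{key_sec}

In sections \ref{key_sec}--\ref{end_sec}, $G$, $H$ and $\chi$ are as in Theorem \ref{corank1_thm}. Put $e = \chi/|\chi|$, and let $\Xi^\pm$ be the $G(F)$-orbit of the point at infinity $\pm e$. We assume that $H(F)$ has a coarse complement $Y$, and we set
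$$
\calY := Y o \subset \calB.
$$
For $\ell > 0$, an {\em $\ell$-chain} is a sequence of points of $\calY$ in which consecutive points are at distance at most $\ell$. Given also a closed ball $B \subset \calB$, we call two points of $\calY \smallsetminus B$ {\em equivalent} if they are joined by a finite $\ell$-chain which avoids $B$.

\begin{lemma} \label{key_lemma}
One can choose $\ell$, $B$ and $T > 0$ so that the following statements hold.
\begin{enumerate}
\item[(I)] For each $\xi \in \Xi^+ \cup \Xi^-$, the set $\{ y \in \calY ~|~ b_\xi(y) < -T \}$ is nonempty and lies in a single equivalence class $c(\xi)$.
\item[(II)] We have $c(e) \neq c(-e)$.
\item[(III)] If $e_1, e_2 \in We$ are distinct, then $c(e_1) = c(-e_2)$.
\end{enumerate}
\end{lemma}

Theorem \ref{corank1_thm} follows at once. Indeed, if $e, e', e''$ are distinct elements of $We$, then (III) gives
$$
c(e) = c(-e') = c(e'') = c(-e),
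$$
and this contradicts (II).

We prove Lemma \ref{key_lemma} in the next three sections.

\section{Some facts about angles and leaves}

\subsection{Angles}

For $p, x \in \calB$ and a point at infinity $\xi$, put
$$
\varphi_{p,\xi}(x) := d(p,x) \cos \angle_p(\xi, x),
$$
where $\angle_p$ is the Alexandrov angle, and $\varphi_{p,\xi}(p) := 0$.

\begin{lemma} \label{phi_lemma}
\begin{enumerate}
\item[(a)] The function $\varphi_{p,\xi}$ is $1$-Lipschitz.
\item[(b)] We have $\varphi_{p,\xi}(x) \geq b_\xi(p) - b_\xi(x)$.
\item[(c)] Suppose $p$ lies on a geodesic line with ends $\xi$ and $\xi'$. Then $\varphi_{p,\xi} + \varphi_{p,\xi'} \leq 0$, and $b_\xi + b_{\xi'}$ attains its minimum at $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the triangle inequality for angles, and the inequality
\begin{equation} \label{cosine}
d(x,x')^2 \geq s^2 + s'^2 - 2ss' \cos \angle_p(x,x'), \qquad s = d(p,x), \quad s' = d(p,x'),
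\end{equation}
which holds in any ${\rm CAT}(0)$ space (\cite{BrH}, Chapters I.1 and II.1).

Let $\theta = \angle_p(\xi,x)$ and $\theta' = \angle_p(\xi,x')$. Since $|\theta - \theta'| \leq \angle_p(x,x')$, the right side of (\ref{cosine}) is at least
$$
s^2 + s'^2 - 2ss'\cos(\theta - \theta') \geq (s\cos\theta - s'\cos\theta')^2.
$$
This proves (a). For (b), apply (\ref{cosine}) with $x'$ on the ray from $p$ to $\xi$, and let $s' \rightarrow \infty$.

In (c) we have $\angle_p(\xi,x) + \angle_p(x,\xi') \geq \pi$, which gives the first assertion. If $\gamma$ is the line, with $\gamma(0) = p$, then $d(x,\gamma(t)) + d(x,\gamma(-t)) \geq 2t$. Letting $t \rightarrow \infty$ gives the second assertion.
\end{proof}

Next define
$$
\delta(x,x') := \min_{w \in W} |\langle \mu(x,x'), we \rangle|.
$$
This function is symmetric and $G(F)$-invariant, and $\delta \leq d$.

\begin{lemma} \label{delta_lemma}
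We have $\delta(p,x) = \min_{\xi \in \Xi^+} |\varphi_{p,\xi}(x)|$. Hence $\delta$ is $1$-Lipschitz in each variable.
\end{lemma}

\begin{proof}
Let $\xi \in \Xi^+$. By subsection \ref{infinity_subsec}, if $p'$ is the point at distance $t$ from $p$ on the ray to $\xi$, then $\mu(p,p')$ is the class of $te$. For small $t > 0$ the segment $[p,p']$ lies in a closed facet. After translating by an element of $G(F)$, we may therefore assume that $p$, $p'$ and $x$ all lie in $\calA$. Then $p' - p = t\,we$ for some $w \in W$, and $\varphi_{p,\xi}(x) = \langle x - p, we \rangle$. Conversely, when $p, x \in \calA$ each value $\langle x - p, we\rangle$ is attained, by taking $\xi = we$. This proves the formula, and the last assertion follows from Lemma \ref{phi_lemma}, (a).
\end{proof}

\begin{Remark}
This is the step which requires $F$ to be nonarchimedean. In a symmetric space, $\varphi_{p,\xi}(x)$ in general takes a whole interval of values as $\xi$ runs over $\Xi^+$.
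\end{Remark}

\subsection{Leaves}

A {\em leaf} is a subset of $\calB$ of the form $Z_g := gH(F)o$, with $g \in G(F)$. Let $a = \chi(\varpi)^{\pm 1}$, with the sign chosen so that $a$ translates $\calA$ by $\tau e$, where $\tau = |\chi|$. Choose $r_0 > 0$ such that every point of $\calA$ is within $r_0$ of $A(F)o$, and every point of $e^\perp$ is within $r_0$ of $A_H(F)o$.

\begin{lemma} \label{leaf_lemma}
\begin{enumerate}
\item[(a)] The group $H(F)$ fixes $\pm e$ and preserves the functions $b_{\pm e}$.
\item[(b)] If $x$ and $x'$ lie in the same leaf, then $\delta(x,x') = 0$.
\item[(c)] For any $x, x' \in \calB$, some leaf passes within $r_0$ of $x$ and within $\delta(x,x') + 2r_0$ of $x'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a). An element $h \in H(F)$ commutes with $a$, so $d(ha^jo, a^jo)$ is independent of $j \in \mathbb Z$. Thus $h$ fixes $\pm e$, and $b_{\pm e} \circ h - b_{\pm e}$ is a constant. These constants define two continuous homomorphisms $H(F) \rightarrow \mathbb R$. They vanish on $A_H(F)$, so they are bounded by (\ref{Cartan}) applied to $H$. Hence they are zero.

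Part (b). We may assume $x = o$ and $x' = ho$ with $h \in H(F)$. By (a) and Lemma \ref{phi_lemma}, (b), both numbers $\varphi_{o,\pm e}(ho)$ are nonnegative. By Lemma \ref{phi_lemma}, (c), both are zero. Now apply Lemma \ref{delta_lemma}.

Part (c). Translating successively by elements of $G(F)$, $N(F)$ and $A(F)$, we may assume that $x, x' \in \calA$, that $\delta(x,x') = |\langle x' - x, e \rangle|$, and that $|x| \leq r_0$. Then $x'$ is within $\delta(x,x') + r_0$ of $e^\perp$, so the leaf $Z_1$ will do.
\end{proof}

\section{Chains in a coarse complement}

\subsection{Connectedness}

Definition \ref{cc_defn} provides a number $R_0 > 0$ and a nondecreasing function $\rho$ with the following properties.
\begin{enumerate}
\item[(C)] Every leaf passes within $R_0$ of some point of $\calY$.
\item[(P)] If one leaf passes within $R$ of both $y \in \calY$ and $y' \in \calY$, then $d(y,y') \leq \rho(R)$.
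\end{enumerate}
Indeed, if $g \in yCH(F)$ with $y \in Y$, then $Z_g$ meets $yCo$, and this gives (C). If $y, y' \in Y$ and a leaf passes within $R$ of $yo$ and $y'o$, then $y^{-1}y' \in DH(F)D$ for the compact set $D = \{ g ~|~ d(o,go) \leq R\}$, and this gives (P).

By (P) and Lemma \ref{leaf_lemma}, (c), we have
\begin{equation} \label{d_vs_delta}
d(y,y') \leq \rho(\delta(y,y') + 2r_0) \qquad \mbox{for all } y, y' \in \calY.
\end{equation}
Put $R_1 = R_0 + 2r_0 + 1$, and fix once and for all
$$
\ell := \rho(R_1 + 2r_0 + \tau) + 1.
$$

\begin{lemma} \label{connected}
Any two points $y, y' \in \calY$ are joined by an $\ell$-chain with at most $d(y,y') + 1$ steps.
\end{lemma}

\begin{proof}
If $\delta(y,y') < R_1$, then $d(y,y') \leq \ell$ by (\ref{d_vs_delta}), and one step suffices.

Suppose $\delta(y,y') \geq R_1$. Work in an apartment containing $y$ and $y'$, and move $y$ a distance $R_1$ along the direction $\pm we$ which realizes the minimum defining $\delta(y,y')$. With the right choice of sign, we reach a point $x$ with
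$$
d(x,y) = R_1, \qquad \delta(x,y') \leq \delta(y,y') - R_1.
$$
By Lemma \ref{leaf_lemma}, (c), some leaf $Z$ passes within $r_0$ of $x$ and within $\delta(x,y') + 2r_0$ of $y'$. By (C), it passes within $R_0$ of a point $y'' \in \calY$. Property (P) gives $d(y,y'') \leq \rho(R_1 + r_0) \leq \ell$. Since $\delta$ vanishes on $Z \times Z$ and is $1$-Lipschitz in each variable,
$$
\delta(y'',y') \leq R_0 + \delta(x,y') + 2r_0 \leq \delta(y,y') - 1.
$$
Replace $y$ by $y''$ and repeat. We arrive at the first case after at most $\delta(y,y') \leq d(y,y')$ steps.
\end{proof}

\subsection{The chain attached to an element of $G(F)$} \label{line_subsec}

Let $g \in G(F)$. Put $\xi^\pm_g = g(\pm e)$ and $b^\pm_g(x) = b_{\pm e}(g^{-1}x)$. Thus $b^\pm_g = b_{\xi^\pm_g} + b^\pm_g(o)$. Using (C), choose for each $j \in \mathbb Z$ points
$$
p_j(g) \in Z_{ga^j}, \qquad y_j(g) \in \calY, \qquad \mbox{with } d(p_j(g), y_j(g)) \leq R_0.
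$$

Since $a$ commutes with $H(F)$, we have $Z_{ga^j} = gH(F)a^jo$. This has two consequences. First, every point of $Z_{ga^{j+1}}$ is within $\tau$ of $Z_{ga^j}$. By (P), the sequence $(y_j(g))_{j \in \mathbb Z}$ is therefore an $\ell$-chain. Second, $p_j(g) = gha^jo$ for some $h \in H(F)$. By Lemma \ref{leaf_lemma}, (a), this point lies on the geodesic line $gh(\mathbb R e)$, whose ends are $\xi^\pm_g$, and
\begin{equation} \label{levels}
b^\pm_g(p_j(g)) = \mp j\tau.
\end{equation}
In particular $b^\pm_g(y_j(g)) \rightarrow -\infty$ as $j \rightarrow \pm\infty$.

The next lemma says that no chain can bypass one of the points $p_j(g)$. Put
$$
r_1 := R_0 + \rho(\ell + R_0 + 2r_0).
$$

\begin{lemma} \label{bottleneck}
Let $p = p_j(g)$. Suppose $y, y' \in \calY$ satisfy $b^+_g(y) < b^+_g(p)$ and $b^-_g(y') < b^-_g(p)$. Then every $\ell$-chain joining $y$ and $y'$ contains a point within $r_1$ of $p$.
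\end{lemma}

\begin{proof}
Write $\varphi^\pm$ for $\varphi_{p,\xi^\pm_g}$. By Lemma \ref{phi_lemma}, (b), we have $\varphi^+(y) > 0$ and $\varphi^-(y') > 0$. By part (c) of that lemma, $\varphi^+(y') < 0$. Since $\varphi^+$ is $1$-Lipschitz, the chain contains a point $z$ with $|\varphi^+(z)| \leq \ell$. Lemma \ref{delta_lemma} gives $\delta(p,z) \leq \ell$, and so $\delta(y_j(g),z) \leq \ell + R_0$. Now (\ref{d_vs_delta}) shows that $d(p,z) \leq r_1$.
\end{proof}

\section{End of proof of the corank one theorem} \label{end_sec}

We now prove Lemma \ref{key_lemma}. Let $B$ be the closed ball with center $o$ and radius $r := d(o,p_0(1)) + r_1$. It contains every point within $r_1$ of $p_0(1)$, and in particular it contains $y_0(1)$. Put $r_2 = r_1 + \ell(2r_1 + 1)$. Fix an integer $m$ with
$$
m\tau > r + r_0 + r_2,
$$
and set $T := m\tau + r_0$.

\subsection{Deep points of a horoball}

We prove (I) for $\xi \in \Xi^+$. The proof for $\xi \in \Xi^-$ is the same, with the signs exchanged and $p_{-m}(g)$ in place of $p_m(g)$.

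The ray from $o$ to $\xi$ lies in an apartment $g\calA$. Multiplying $g$ on the right by elements of $N(F)$ and $A(F)$, we may assume that $\xi = \xi^+_g$ and $d(o,go) \leq r_0$. Then $|b^\pm_g(o)| \leq r_0$. The set in (I) contains $y_j(g)$ for large $j$, so it is nonempty. It is disjoint from $B$ because $T > r$.

Let $p = p_m(g)$. By (\ref{levels}) we have $d(o,p) \geq m\tau - r_0 > r + r_2$, so no point within $r_2$ of $p$ lies in $B$. By Lemma \ref{connected}, any two points of $\calY$ within $r_1$ of $p$ are joined by an $\ell$-chain which stays within $r_2$ of $p$. Hence all such points are equivalent.

Now let $y \in \calY$ satisfy $b_\xi(y) < -T$. Then
$$
b^+_g(y) < -m\tau = b^+_g(p).
$$
Join $y$ to $y_0(1)$ by an $\ell$-chain, and stop the chain at its first point $y'$ in $B$. We have
$$
b^-_g(y') \leq r + r_0 < m\tau = b^-_g(p).
$$
By Lemma \ref{bottleneck}, the stopped chain contains a point $z$ within $r_1$ of $p$. Since $z \notin B$, it comes before $y'$, and so $y$ is equivalent to $z$. The class of $z$ does not depend on $y$. This proves (I).

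It follows from (I) and (\ref{levels}) that, for every $g \in G(F)$,
\begin{equation} \label{ends}
y_j(g) \in c(\xi^+_g) \quad \mbox{and} \quad y_{-j}(g) \in c(\xi^-_g) \qquad \mbox{for all large } j.
\end{equation}

\subsection{Opposite points}

For large $j$, Lemma \ref{bottleneck} applies with $g = 1$, $p = p_0(1)$, $y = y_j(1)$ and $y' = y_{-j}(1)$. So every $\ell$-chain joining $y_j(1)$ and $y_{-j}(1)$ meets $B$. In view of (\ref{ends}), this proves (II).

\subsection{Points which are not opposite}

Let $e_1 = n_1e$ and $e_2 = n_2e$ be distinct, with $n_1, n_2 \in N(F)$. By the density of the big cell, there are $u_k \in P^+(F)$ and $v_k \in P^-(F)$ with $u_kv_k \rightarrow n_1^{-1}n_2$. Put $g_k = n_1u_k$. Then
$$
\xi^+_{g_k} = e_1, \qquad \xi_k := \xi^-_{g_k} = n_1u_kv_k(-e).
$$
Since $n_1u_kv_k \rightarrow n_2$, the functions $b_{\xi_k}$ converge pointwise to $b_{-e_2}$.

Choose $y \in \calY$ with $b_{-e_2}(y) < -T$. As $e_1 \neq e_2$, we may also choose $x \in \calA$ with
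$$
b_{e_1}(x) + b_{-e_2}(x) = \langle e_2 - e_1, x\rangle < -2(r + R_0).
$$
Fix $k$ so large that both inequalities still hold with $\xi_k$ in place of $-e_2$. The first one shows that $c(\xi_k) = c(-e_2)$.

Each point $p = p_j(g_k)$ lies on a geodesic line with ends $e_1$ and $\xi_k$. By Lemma \ref{phi_lemma}, (c),
$$
-2d(o,p) \leq (b_{e_1} + b_{\xi_k})(p) \leq (b_{e_1} + b_{\xi_k})(x) < -2(r + R_0).
$$
Thus $d(o,p_j(g_k)) > r + R_0$ for all $j$, and the $\ell$-chain $(y_j(g_k))_{j \in \mathbb Z}$ avoids $B$. By (\ref{ends}) we get $c(e_1) = c(\xi_k) = c(-e_2)$. This proves (III). Lemma \ref{key_lemma} and Theorem \ref{corank1_thm} are now established. \qed

\section{Passing to intermediate subgroups} \label{intermediate_sec}

\subsection{Restriction of coarse complements}

\begin{lemma} \label{heredity}
Let $H \subset G' \subset G$. If $H(F)$ has a coarse complement in $G(F)$, then it has one in $G'(F)$.
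\end{lemma}

\begin{proof}
Let $Y$ and $C$ be as in Definition \ref{cc_defn}, and put $Y' = YC \cap G'(F)$. Write $g' \in G'(F)$ as $ych$ with $y \in Y$, $c \in C$ and $h \in H(F)$. Then $yc = g'h^{-1}$ lies in $Y'$. Hence $G'(F) = Y'H(F)$.

Let $D$ be compact, and let $y_1c_1, y_2c_2 \in Y'$ satisfy $(y_1c_1)^{-1}y_2c_2 \in DH(F)D$. Then $y_1^{-1}y_2 \in CD\,H(F)\,DC^{-1}$, so $y_1^{-1}y_2$ lies in a compact set depending only on $D$. The same is then true of $(y_1c_1)^{-1}y_2c_2$. Since $G'(F)$ is closed in $G(F)$, this proves (ii) for $Y'$.
\end{proof}

\subsection{Subgroups of equal rank}

We need the Calabi--Markus phenomenon for coarse complements. The usual proof applies.

\begin{lemma} \label{CM}
Suppose $H \subset G$ are connected reductive groups of the same $F$-rank. If $H(F)$ has a coarse complement in $G(F)$, then $H$ contains every isotropic simple factor of $G$.
\end{lemma}

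\begin{proof}
We may take $A \subset H$. By (\ref{Cartan}) we have $G(F) = DH(F)D$ with $D$ compact, so a coarse complement is relatively compact. Hence $G(F)/H(F)$ is compact.

The variety $G/H$ is affine because $H$ is reductive \cite{Ri}. Let $U$ be a root group of $G$. In affine coordinates, the morphism $U \rightarrow G/H$ is given by polynomials which are bounded on $U(F) \cong F^{\dim U}$. They are therefore constant, and $U \subset H$. The root groups generate the isotropic simple factors, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{overgroup_thm}}

Suppose $H(F)$ has a coarse complement. By Lemma \ref{heredity} we may assume $G = G'$. Let $A$ be a maximal $F$-split torus of $G$ which normalizes $H$, and choose the inner product to be rational on $X_*(A)$.

The group $HA$ is connected reductive, with derived group $H_{\rm der}$ and maximal $F$-split torus $A$. Since $H$ is normal in $HA$, the largest subtorus $A_H$ of $A \cap H$ is a maximal $F$-split torus of $H$. Put $\fa_H = X_*(A_H)_{\mathbb R}$. A root $\beta$ of $A$ in $HA$ belongs to $\Phi$. Its reflection lies in $W$ and so is orthogonal. Thus $\beta$ is proportional to its coroot, and $\beta \in \fa_H$. It follows that a cocharacter of $A$ which is orthogonal to $\fa_H$ acts trivially on ${\rm Lie}(HA)$, and therefore commutes with $H$.

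Let $\fb \subset \fa$ be a subspace spanned by $\fa_H$ and some roots. Let $M$ be the centralizer of the subtorus of $A$ corresponding to $\fb^\perp$. This is a Levi subgroup with root system $\Phi \cap \fb$, and we have just seen that it contains $H$. Put
$$
G_{\fb} := M_{\rm der} H.
$$
This is a connected normal subgroup of $M$, hence is reductive. The largest subtorus of $A \cap G_{\fb}$ is a maximal $F$-split torus of $G_{\fb}$. Its cocharacter space is spanned by $\Phi \cap \fb$ and $\fa_H$, so it equals $\fb$. By Lemma \ref{heredity}, $H(F)$ has a coarse complement in $G_{\fb}(F)$.

Let $H_1$ be an isotropic simple factor of $H$ which is not normal in $G$, and let $\beta$ be a root of $A$ in $H_1$. Let $\Phi_1$ be the irreducible component of $\Phi$ containing $\beta$, and let $G_1$ be the corresponding simple factor of $G$.

\smallskip

\noindent {\bf Case 1:} $\Phi_1 \subset \fa_H$. Take $\fb = \fa_H$. Then $G_1$ is a simple factor of $G_{\fb}$, and $G_{\fb}$ has the same $F$-rank as $H$. By Lemma \ref{CM} we have $G_1 \subset H$, so $G_1$ is a simple factor of $H$. It shares the root $\beta$ with $H_1$, hence $H_1 = G_1$. This is impossible, since $H_1$ is not normal in $G$.

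\smallskip

\noindent {\bf Case 2:} $\Phi_1 \not\subset \fa_H$. Let $V$ be the span of the roots in $\Phi_1$ which are not orthogonal to $\beta$. For $\gamma \in \Phi_1$, the reflection $s_\gamma$ preserves $V$, because either $\gamma \in V$ or $s_\gamma$ fixes $\beta$. Since $\Phi_1$ is irreducible and $V \neq 0$, we get $\Phi_1 \subset V$. Hence there is a root $\alpha \in \Phi_1$ with
$$
\alpha \notin \fa_H, \qquad \langle \alpha, \beta \rangle \neq 0.
$$

Take $\fb = \fa_H + \mathbb R\alpha$, and let $\chi$ be a cocharacter spanning the line $\fb \cap \fa_H^\perp$. Then $\chi$ commutes with $H$, and $\langle \alpha, \chi\rangle \neq 0$. So $s_\alpha\chi = \chi - t\alpha$ with $t \neq 0$. The inner products of $\beta$ with
$$
\chi, \qquad s_\alpha\chi, \qquad s_\beta s_\alpha \chi
$$
are $0$, $-t\langle \alpha,\beta\rangle$ and $t\langle \alpha,\beta\rangle$. These three vectors are therefore distinct, and they lie in one orbit of the relative Weyl group of $G_{\fb}$. This contradicts Theorem \ref{corank1_thm}, applied to $H \subset G_{\fb}$. \qed

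\section{Subgroups with anisotropic derived group} \label{toral_sec}

\subsection{Margulis' argument}

Let $G$ be almost $F$-simple, of $F$-rank at least $2$. Let $G^+ \subset G(F)$ be the subgroup generated by the $F$-points of the unipotent radicals of parabolic subgroups. We use three known facts.
\begin{enumerate}
\item[(1)] The subgroup $G^+$ is closed, normal and cocompact in $G(F)$ (\cite{BoT73}, 6.14).
\item[(2)] The group $G(F)$ has Kazhdan's property (T) (\cite{Ma91}, III.5), and hence so does $G^+$.
\item[(3)] Every proper open subgroup of $G^+$ is compact (a theorem of Tits, see \cite{Pr}).
\end{enumerate}

\begin{prop} \label{toral_prop}
Let $H \subset G$ be a connected reductive subgroup such that $H_{\rm der}$ is anisotropic and $H(F)$ is not compact. Then $G(F)/H(F)$ has no compact quotient.
\end{prop}

\begin{proof}
We follow \cite{Ma97}. Suppose $\Gamma$ gives a compact quotient. Then $H(F)$ acts properly and cocompactly on $X = \Gamma \backslash G(F)$. Since $H(F)$ is not compact, a nonempty compact open subset of $X$ has infinitely many disjoint translates, so $X$ has infinite volume. The representation $\pi$ of $G(F)$ on $L^2(X)$ has no nonzero $G^+$-fixed vector $f$. Otherwise, averaging $|f|^2$ over $G(F)/G^+$ would give a nonzero integrable constant function.

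Let $J$ be the Iwahori subgroup of an alcove in $\calA$, and let $E$ be the orthogonal projection onto the $J$-fixed vectors. For $\lambda \in X_*(A)$ put $T_\lambda = E\pi(\lambda(\varpi))E$. The Iwahori factorization of $J$ shows that $T_\lambda T_{\lambda'} = T_{\lambda + \lambda'}$ whenever $\lambda$ and $\lambda'$ lie in a common closed Weyl chamber.

\smallskip

\noindent {\bf Claim:} If $\lambda \neq 0$, then $\|T_\lambda^k\| < 1$ for some $k \geq 1$.

\smallskip

\noindent {\em Proof:} Put $J_n = \lambda(\varpi)^{-n}J\lambda(\varpi)^n$. The groups $J_n$, $n \geq 0$, generate an open subgroup which contains the $F$-points of the unipotent radical of a proper parabolic subgroup. By (3) it contains $G^+$. So a compact Kazhdan set for $G^+$ lies in $(J_0 \cup \dots \cup J_k)^k$ for some $k \geq 1$. Hence there is $\kappa > 0$ such that each unit vector $v$ is at distance at least $\kappa$ from the space of $J_n$-fixed vectors, for some $n \leq k$. If $v$ is $J$-fixed, its projection to that space has norm $\|T_\lambda^n v\|$. Therefore $\|T^k_\lambda v\| \leq \|T^n_\lambda v\| \leq \sqrt{1 - \kappa^2}$, which proves the claim.

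\smallskip

The cocharacters in a closed Weyl chamber form a finitely generated monoid. By the claim, it follows that
$$
\Sigma := \sum_{\lambda \in X_*(A)} \|T_\lambda\| < \infty.
$$

We may assume that $A$ contains the maximal $F$-split torus $A_H$ of the center of $H$. As $H_{\rm der}$ is anisotropic, the elements $\lambda(\varpi)$ with $\lambda \in X_*(A_H)$ form a cocompact subgroup of $H(F)$. So there is a compact $J$-stable set $\Omega \subset X$ whose translates $\Omega\lambda(\varpi)$ cover $X$. For any compact $J$-stable set $\Omega' \subset X$ we get
$$
{\rm vol}(\Omega') \leq \sum_{\lambda} {\rm vol}(\Omega' \cap \Omega\lambda(\varpi)) = \sum_\lambda (T_\lambda 1_{\Omega'}, 1_\Omega) \leq \Sigma \, {\rm vol}(\Omega')^{1/2} \, {\rm vol}(\Omega)^{1/2}.
$$
Thus ${\rm vol}(X) \leq \Sigma^2 \, {\rm vol}(\Omega) < \infty$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main_thm}}

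Suppose first that $H$ has an isotropic simple factor. This factor is not normal in $G$, because $G$ is almost $F$-simple and $H \neq G$. So Theorem \ref{overgroup_thm} applies with $G' = G$.

Otherwise $H_{\rm der}$ is anisotropic. If $G$ has $F$-rank at least $2$, we apply Proposition \ref{toral_prop}. If not, then $G$ and $H$ both have $F$-rank $1$, since $H(F)$ is not compact. A compact quotient would then force $H = G$, by Lemma \ref{CM}. \qed

\section{Examples} \label{examples_sec}

\subsection{Regular subgroups}

\begin{cor}
Let $G$ be almost $F$-simple, and let $M$ be a proper Levi subgroup which is not minimal. Then $G(F)/M_{\rm der}(F)$ has no compact quotient. The same holds with $M_{\rm der}$ replaced by any isotropic connected normal subgroup of $M$.
\end{cor}

\begin{proof}
The group $M$ contains a maximal $F$-split torus of $G$, and $M_{\rm der}$ is isotropic because $M$ is not minimal. Apply Theorem \ref{main_thm}.
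\end{proof}

This covers, for example, the split spaces ${\rm Sp}_{2n}/{\rm Sp}_{2m}$ for $n > m \geq 1$, ${\rm Sp}_{2n}/{\rm SL}_n$ for $n \geq 2$, $F_4/{\rm Sp}_6$, $E_7/E_6$ and $E_8/E_7$. It also covers ${\rm SL}_n(D)/{\rm SL}_m(D)$ for $n > m \geq 2$ and any central division algebra $D$ over $F$.

\subsection{Subgroups which need not be regular}

Let $V_1$ be an isotropic nondegenerate space of one of the following kinds: symplectic, hermitian for a separable quadratic extension of $F$, or quadratic with ${\rm char}(F) \neq 2$. Let $V'$ be the orthogonal sum of $V_1$ and a hyperbolic plane. Let $H_1 \subset G'_1$ be the groups of isometries of determinant $1$ of $V_1$ and $V'$.

\begin{cor}
Let $H_2$ be any connected reductive group, and let $G$ be any connected reductive group containing $G'_1 \times H_2$. Then $G(F)/(H_1 \times H_2)(F)$ has no compact quotient.
\end{cor}

\begin{proof}
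By Lemma \ref{heredity}, it suffices to rule out a coarse complement when $G = G'_1 \times H_2$. Let $\chi$ be the cocharacter which acts by ${\rm diag}(t,t^{-1})$ on the added plane and trivially on $V_1$. With the standard inner product for $G'_1$, it is orthogonal to a maximal $F$-split torus of $H_1 \times H_2$, and this subgroup has corank one. The Witt index $s$ of $V'$ is at least $2$, and the Weyl orbit of $\chi$ has $2s$ elements. Apply Theorem \ref{corank1_thm}.
\end{proof}

Thus the Stiefel varieties ${\rm SO}(V)/{\rm SO}(V_1)$ and ${\rm SU}(V)/{\rm SU}(V_1)$ have no compact quotient if both $V_1$ and its orthogonal complement in $V$ are isotropic. The same holds for ${\rm SL}_n/{\rm Sp}_{2m}$ when $n \geq 2m + 2 \geq 4$, and for ${\rm SL}_n/{\rm SO}(V_1)$ when $n \geq \dim V_1 + 2$.

\subsection{The hypotheses cannot be omitted}

Assume ${\rm char}(F) = 0$, so that uniform lattices exist \cite{BH}.

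\begin{Remark}
The bound $|W\chi| \geq 3$ in Theorem \ref{corank1_thm} is sharp. Take $G = {\rm GL}_2$, $\chi(t) = {\rm diag}(t,1)$ and $H = \{ {\rm diag}(1,t) \}$. Then $|W\chi| = 2$. The group ${\rm SL}_2(F)$ acts simply transitively on $G(F)/H(F)$, and its uniform lattices give compact quotients.
\end{Remark}

\begin{Remark}
Theorem \ref{main_thm} fails without regularity, as the analogue of a familiar real example shows. Let $V$ be a nondegenerate hermitian space of dimension $3$ over a quadratic extension of $F$. Choose a vector $v$ of nonzero length whose orthogonal complement is anisotropic. By Witt's theorem, ${\rm SU}(V)(F)$ acts transitively, with compact stabilizers, on the set of vectors having the same length as $v$. This set therefore has compact quotients. Viewing $V$ as a quadratic space of dimension $6$ over $F$, we can write it as ${\rm SO}_6(F)/{\rm SO}_5(F)$. Here ${\rm SO}_6$ is almost simple, and ${\rm SO}_5(F)$ is not compact because every quadratic form in five variables over $F$ is isotropic.
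\end{Remark}

\begin{thebibliography}{BoT73}

\bibitem[Be]{Be} Y. Benoist, {\em Actions propres sur les espaces homog\`enes r\'eductifs}, Ann. of Math. {\bf 144} (1996), 315--347.

\bibitem[BH]{BH} A. Borel, G. Harder, {\em Existence of discrete cocompact subgroups of reductive groups over local fields}, J. Reine Angew. Math. {\bf 298} (1978), 53--64.

\bibitem[BoT65]{BoT65} A. Borel, J. Tits, {\em Groupes r\'eductifs}, Publ. Math. IH\'ES {\bf 27} (1965), 55--150.

\bibitem[BoT73]{BoT73} A. Borel, J. Tits, {\em Homomorphismes ``abstraits'' de groupes alg\'ebriques simples}, Ann. of Math. {\bf 97} (1973), 499--571.

\bibitem[BrH]{BrH} M. Bridson, A. Haefliger, {\em Metric spaces of non-positive curvature}, Grundlehren Math. Wiss. {\bf 319}, Springer, 1999.

\bibitem[BT]{BT} F. Bruhat, J. Tits, {\em Groupes r\'eductifs sur un corps local. I}, Publ. Math. IH\'ES {\bf 41} (1972), 5--251.

\bibitem[CM]{CM} E. Calabi, L. Markus, {\em Relativistic space forms}, Ann. of Math. {\bf 75} (1962), 63--76.

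\bibitem[HR]{HR} T. Haines, S. Rostami, {\em The Satake isomorphism for special maximal parahoric Hecke algebras}, Represent. Theory {\bf 14} (2010), 264--284.

\bibitem[Ka]{Ka} F. Kassel, {\em Proper actions on corank-one reductive homogeneous spaces}, J. Lie Theory {\bf 18} (2008), 961--978.

\bibitem[KMT]{KMT} F. Kassel, Y. Morita, N. Tholozan, {\em Compact quotients of homogeneous spaces and homotopy theory of sphere bundles}, arXiv:2601.05857.

\bibitem[KT]{KT} F. Kassel, N. Tholozan, {\em Sharpness of proper and cocompact actions on reductive homogeneous spaces}, arXiv:2410.08179.

\bibitem[Ko89]{Ko89} T. Kobayashi, {\em Proper action on a homogeneous space of reductive type}, Math. Ann. {\bf 285} (1989), 249--263.

\bibitem[Ko96]{Ko96} T. Kobayashi, {\em Criterion for proper actions on homogeneous spaces of reductive groups}, J. Lie Theory {\bf 6} (1996), 147--163.

\bibitem[LZ]{LZ} F. Labourie, R. Zimmer, {\em On the non-existence of cocompact lattices for ${\rm SL}(n)/{\rm SL}(m)$}, Math. Res. Lett. {\bf 2} (1995), 75--77.

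\bibitem[Ma91]{Ma91} G. Margulis, {\em Discrete subgroups of semisimple Lie groups}, Ergeb. Math. Grenzgeb. (3) {\bf 17}, Springer, 1991.

\bibitem[Ma97]{Ma97} G. Margulis, {\em Existence of compact quotients of homogeneous spaces, measurably proper actions, and decay of matrix coefficients}, Bull. Soc. Math. France {\bf 125} (1997), 447--456.

\bibitem[Pr]{Pr} G. Prasad, {\em Elementary proof of a theorem of Bruhat-Tits-Rousseau and of a theorem of Tits}, Bull. Soc. Math. France {\bf 110} (1982), 197--202.

\bibitem[Ri]{Ri} R. W. Richardson, {\em Affine coset spaces of reductive algebraic groups}, Bull. London Math. Soc. {\bf 9} (1977), 38--41.

\bibitem[Sh]{Sh} Y. Shalom, {\em Rigidity, unitary representations of semisimple groups, and fundamental groups of manifolds with rank one transformation group}, Ann. of Math. {\bf 152} (2000), 113--182.

\bibitem[Tits]{Tits} J. Tits, {\em Reductive groups over local fields}, Proc. Sympos. Pure Math. {\bf 33}, part 1, Amer. Math. Soc., 1979, 29--69.

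\end{thebibliography}

\end{document}
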